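\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rlo}{\underline{R}}
\newcommand{\Rup}{\overline{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sign}{sign}

\title{Multivariate Convex Regression at the Minimax Rate\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an estimator of a Lipschitz convex function on $\RR^d$ whose absolute and root-mean-square errors are of the minimax order $n^{-2/(d+4)}$, with no logarithmic factor, and whose running time is polynomial in both $n$ and $d$. The covariates may follow any distribution with a finite moment of order greater than $2+8/d$. The errors need no moments, and no bound on the function or its gradient is supplied to the estimator. Under weaker assumptions, this improves the rate $\widetilde O(n^{-1/d})$ that Blanchet, Glynn, Yan and Zhou obtained for distributionally robust convex regression when $d>4$. It also improves on the near-minimax estimator of Kur and Putterman, which takes time $n^{O(d)}$, loses a power of $\log n$, and needs a known covariate density bounded above and below. The method repeatedly lowers a convex upper confidence bound, using a Harnack-type inequality on the Macbeath regions of that bound.
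\end{abstract}

\section{Introduction}

In many regression problems convexity is the only structure that can be assumed. Cost functions, option prices and the value functions of dynamic programs are familiar examples. We observe $(X_1,Y_1),\dots,(X_n,Y_n)\in\RR^d\times\RR$ from the model
\begin{equation}\label{eq.model}
Y_i=f_*(X_i)+\calE_i,
\end{equation}
where $f_*:\RR^d\to\RR$ is convex and Lipschitz and the errors have median zero. We write $\|\nabla f\|_\infty$ for the supremum of the $\ell_\infty$-norms of the subgradients of a convex function $f$. For $p\in\{1,2\}$, the empirical loss is
\[
l_p(f,g):=\Big(\frac1n\sum_{i=1}^n|f(X_i)-g(X_i)|^p\Big)^{1/p}.
\]
We use the same notation when an argument is a vector of $n$ fitted values.

Blanchet, Glynn, Yan and Zhou \cite{BGYZ} introduced distributionally robust convex regression (DRCR), which minimizes the worst absolute error over a Wasserstein ball of radius $\delta$ around the sample. They showed that this amounts to minimizing
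\begin{equation}\label{eq.drcr}
\frac1n\sum_{i=1}^n|Y_i-f(X_i)|+\delta\|\nabla f\|_\infty,
\end{equation}
which is a linear program. Their main theorem assumes $d>4$, symmetric sub-Gaussian errors with a positive continuous density near zero, and $\EE\exp(\alpha\|X\|_\infty^\gamma)<\infty$ for some $\alpha,\gamma>0$. It bounds the $l_1$ loss by $Cn^{-1/d}(\log n)^{(\gamma+3)/(2\gamma)}$ with probability tending to one. For every $d>4$ this is polynomially slower than the minimax rate
\[
\delta_n:=n^{-2/(d+4)}.
\]
To our knowledge, the only estimator known to come within logarithmic factors of $\delta_n$ in time polynomial in $n$, for $d>4$, is that of Kur and Putterman \cite{KP}. The exponent of its running time grows with $d$, and it requires a known and nearly uniform covariate distribution.

\textbf{We make two contributions.}
\begin{enumerate}[leftmargin=*]
\item[i)] We show that a convex upper bound $g\ge f_*$ determines neighborhoods on which its own error can be estimated by local averaging. For each $\eps\in(0,1]$, a cube can be split into $O(\eps^{-d/2})$ cells, depending only on $g$, on each of which
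\[
\max\,(g-f_*)\le 4\min\,(g-f_*)+3\eps
\]
(Theorem \ref{thm.structure}).

\item[ii)] We use this to build a convex estimator $\widehat f$ such that, for $p=1$ or $p=2$ and with probability tending to one,
\[
l_p(\widehat f,f_*)+\|\widehat f-f_*\|_{L^p(P_X)}\le C\,n^{-2/(d+4)}
\]
(Theorem \ref{thm.rate}). Here $d\geq1$ is arbitrary, and the covariate law $P_X$ is unknown and is only required to have a moment of order $q>2+8/d$. The empirical bound also holds for deterministic designs. The estimator has no tuning parameter, and its running time is polynomial in $n$ and $d$ jointly.
\end{enumerate}

The difficulty in high dimension is that $f_*$ is nearly affine only on long thin cells of unknown orientation. Searching over all such cells is what costs $n^{O(d)}$ in \cite{KP}. Contribution i) removes the search. We read the cells off the current upper bound, estimate the gap $g-f_*$ on each cell by an order statistic, and subtract a fixed fraction of it. After $O(\log n)$ rounds the error is within a logarithmic factor of $\delta_n$. What remains on each cell is then so small that a net with at most $n$ elements resolves it, and this removes the logarithm. For $p=1$ the last step is the DRCR program \eqref{eq.drcr}, applied to the denoised responses.

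\subsection{Related Literature}

The minimax rate is governed by Bronshtein's entropy bound $\eps^{-d/2}$ for Lipschitz convex functions \cite{Bronshtein}. Risk bounds for multivariate least squares were proved in \cite{Lim,BGS,HW}. Minimax lower bounds appear in \cite{BGS,HW}, together with nearly optimal sieve estimators that are not known to be efficiently computable. Kur, Gao, Guntuboyina and Sen \cite{KGGS} showed that for $d\ge5$ the worst-case root-mean-square error of least squares is $n^{-1/d}$ up to logarithms, so its slow rate is not an artifact of the analysis. The recent sparsified program of Senapati and Blanchet \cite{SB} retains the least squares rate with fewer constraints. Bal\'azs \cite{Balazs} gave a tractable max-affine estimator for sub-Gaussian covariates, with the rate of Lipschitz regression.

The closest result to ours is \cite[Theorem 1]{KP}. It concerns $d\geq5$, a bounded convex domain, a known covariate density bounded above and below, and mean-zero errors of finite variance. It gives squared risk $O(n^{-4/(d+4)}(\log n)^{3d})$ in time $n^{O(d)}$. The authors conjecture that the logarithms are unnecessary for their estimator, and they note both its slow running time and its reliance on random design. We obtain the rate without logarithms by a different estimator. Appendix C covers their error model. Like them, we use sets spanned by data points, but we examine only a few of these sets.

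Several of our tools are borrowed. The cells are Macbeath regions \cite{Macbeath} of an epigraph. The optimal count of such regions for convex bodies is due to Arya, da Fonseca and Mount \cite{AFM}; see also \cite{AAFM}. Theorem \ref{thm.structure}(b) is a version of that count for functions, and the centering in our proof resembles Caffarelli's centered sections \cite{Caffarelli}. D\"umbgen \cite{Duembgen} built confidence bands for univariate convex median curves from sign tests, and Datta, Mukherjee and Sen \cite{DMS} built multivariate bands from multiscale statistics. We also use barycentric spanners \cite{AK}, selection by pairwise tests in the manner of Birg\'e \cite{Birge}, and Lepski's method \cite{Lepski}. Smoothing the data before imposing convexity was studied in \cite{AFMo}. The new elements are the descent of a convex upper bound along its own Macbeath regions and the local refinement that follows it.

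\subsection{Organization}

Section \ref{sect.structure} proves the structural theorem. Section \ref{sect.construction} defines the estimator, and Section \ref{sect.rate} states its guarantees. Appendix A derives these guarantees from a sequence of lemmas, which are proved in Appendix B. Appendix C treats errors with mean zero.

\section{Main Results}

Let $\calF_L$ be the class of convex $f:\RR^d\to\RR$ with $\|\nabla f\|_\infty\le L$. These are the convex functions that are $L$-Lipschitz for the $\ell_1$-norm. The Euclidean norm is $|\cdot|$, and $C_d$ denotes constants depending only on $d$. The symbols $\lfloor\cdot\rfloor_\eps$ and $\lceil\cdot\rceil_\eps$ denote rounding down and up to $\eps\ZZ$.

\subsection{Local structure of a convex upper bound}\label{sect.structure}

Fix $\eps\in(0,1]$. For a convex function $g$ on $\RR^d$, define
\[
M_g(x):=\{v\in\RR^d:\ g(x+v)+g(x-v)-2g(x)\le\eps\}.
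\]
This set is convex and symmetric about the origin. If $\xi\in\partial g(x)$, then
\begin{equation}\label{eq.flat}
0\le g(x+v)-g(x)-\ip{\xi}{v}\le\eps\qquad\text{for }v\in M_g(x),
\end{equation}
because the middle expression is nonnegative and its values at $v$ and $-v$ sum to at most $\eps$.

\begin{theorem}[Harnack inequality and cell count]\label{thm.structure}
Let $g\in\calF_1$ and $\eps\in(0,1]$.
\begin{enumerate}
\item[(a)] Let $f$ be convex with $f\le g$ on $\RR^d$, and put $R=g-f$. Then
\[
R(x+v)\le4R(x+w)+3\eps\qquad\text{for all }x\in\RR^d,\ v\in M_g(x),\ w\in\tfrac12M_g(x).
\]
\item[(b)] The cube $[-1,1]^d$ can be partitioned into at most $K:=C_d\,\eps^{-d/2}$ sets such that $4d(y-x)\in M_g(x)$ whenever $x$ and $y$ lie in the same set.
\end{enumerate}
\end{theorem}

Neither part involves smoothness or a measure on the cube. This is why the design can be arbitrary.

\begin{proof}[Proof of Theorem \ref{thm.structure}]
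(a) Convexity and $f\le g$ give $f(x+v)\ge2f(x)-g(x-v)$. Hence $R(x+v)\le2R(x)+\eps$. They also give $f(x+w)\le\frac12f(x)+\frac12g(x+2w)$, so by \eqref{eq.flat}
\[
R(x+w)\ge\tfrac12R(x)+g(x+w)-\tfrac12g(x)-\tfrac12g(x+2w)\ge\tfrac12R(x)-\tfrac12\eps .
\]
The two inequalities together prove (a).

(b) Put $G(x)=g(x)+|x|^2/2$ and $h=\sqrt\eps$. The set $M_G(x)$ is a symmetric convex body contained in $M_g(x)$ and in the Euclidean ball of radius $h$. Let $\|\cdot\|_x$ be the norm with unit ball $M_G(x)$, so that $|v|\le h\|v\|_x$. For $x\in[-1,1]^d$, consider the closed convex set
\[
\partial_\eps G(x)=\{\xi:\ G(x+v)\ge G(x)+\ip{\xi}{v}-\eps\ \text{ for all }v\}.
\]
Taking $v$ to be a signed coordinate vector shows that it lies in $[-4,4]^d$.

We first bound its width from below. Let $\|v\|_x=1$, choose $\xi_0\in\partial G(x)$, and put $\phi(u)=G(x+u)-G(x)-\ip{\xi_0}{u}$. Then $\phi\ge0$ and $\phi(v)+\phi(-v)=\eps$. For every real $t$ we have $t\phi(v)\le\phi(tv)+\eps$. Indeed, the left side is at most $\eps$ when $t\le1$, and at most $\phi(tv)$ when $t\ge1$. By the Hahn--Banach theorem, the linear functional $tv\mapsto t\phi(v)$ extends to a functional $\ip{\xi_+}{\cdot}$ dominated by the convex function $\phi+\eps$. Thus $\xi_0+\xi_+\in\partial_\eps G(x)$ and $\ip{\xi_+}{v}=\phi(v)$. In the same way there is $\xi_0+\xi_-\in\partial_\eps G(x)$ with $\ip{\xi_-}{-v}=\phi(-v)$. So the range of $\ip{\cdot}{v}$ on $\partial_\eps G(x)$ has length at least $\eps$.

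Let $\xi(x)$ be the centroid of $\partial_\eps G(x)$. By Minkowski's inequality \cite{BF}, the maximum of a linear functional on a convex body in $\RR^d$ exceeds its value at the centroid by at least $1/(d+1)$ times the length of its range. Consequently, for all $z\in\RR^d$,
\begin{equation}\label{eq.growth}
W_x(z):=G(z)-G(x)-\ip{\xi(x)}{z-x}\ \ge\ \frac{\eps}{d+1}\|z-x\|_x-\eps .
\end{equation}

Split $[-4,4]^d$ into at most $C_dh^{-d}$ sets of diameter at most $h/(2d+2)$. Group the points $x\in[-1,1]^d$ according to the set containing $\xi(x)$. Let $x,y$ be in the same group and let $z\in x+M_G(x)$. Since $W_x(z)+W_x(2x-z)\le\eps$ and $W_x\ge-\eps$, we have $W_x(z)\le2\eps$. Therefore
\[
W_y(z)=W_x(z)-W_x(y)+\ip{\xi(x)-\xi(y)}{z-y}\le3\eps+\frac{\eps}{2d+2}\|z-y\|_y .
\]
Comparing with \eqref{eq.growth} at $y$ gives $\|z-y\|_y\le c_0:=8(d+1)$. Taking $z=x$, and then $z=x\pm v$ with $\|v\|_x\leq 1$, we obtain
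\[
\|x-y\|_y\le c_0,\qquad \|\cdot\|_y\le c_0\|\cdot\|_x
\]
for any two points of a group.

Fix a point $z_0$ in a group. The group lies in a $\|\cdot\|_{z_0}$-ball of radius $c_0$. By the usual volume bound, it can be split into at most $(1+16dc_0^2)^d$ sets of $\|\cdot\|_{z_0}$-diameter at most $1/(4dc_0)$. Any $x,y$ in one of these sets satisfy $\|4d(y-x)\|_x\le1$, as required.
\end{proof}

\subsection{Construction of the Estimator}\label{sect.construction}

Steps 1 and 2 below denoise the responses in the \emph{normalized problem}
\begin{equation}\label{eq.normalized}
Y_j=f_*(x_j)+\calE_j,\qquad x_1,\dots,x_n\in[-1,1]^d,\qquad f_*\in\calF_1,\qquad|f_*(0)|\le1 .
\end{equation}
Steps 3 and 4 remove the normalization and produce a convex function. Ties are broken by fixed rules throughout. Given a confidence parameter $N\ge\max\{n,3\}$, set
\[
\eps=\big\lceil n^{2/(d+4)}(\log N)^{-2/d}\big\rceil^{-1},\qquad b=\sqrt{(d+3)\log N},\qquad B=d+1 .
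\]
Then $1/N\le\eps\le1$, $B\in\eps\ZZ$, and $|f_*|\le B$ on the cube.

\paragraph{Envelopes.} For $u\in\RR^n$, define
\begin{equation}\label{eq.envelope}
g_u(x):=\min\Big\{\sum_j\lambda_ju_j+\Big\|x-\sum_j\lambda_jx_j\Big\|_1:\ \lambda_j\ge0,\ \sum_j\lambda_j=1\Big\}.
\end{equation}
Evaluating $g_u$ at a point is a linear program. We have $g_u\in\calF_1$ and $\min_iu_i\le g_u(x_j)\le u_j$. By Jensen's inequality, if $f\in\calF_1$ and $f(x_j)\le u_j$ for all $j$, then $f\le g_u$ on all of $\RR^d$.

\paragraph{Frames and cells.} A \emph{frame} is a tuple of indices $\tau=(i_0,\dots,i_{d'})$, with $0\le d'\le d$, such that the vectors $x_{i_l}-x_{i_0}$, $1\le l\le d'$, are linearly independent. There are at most $n^{d+1}$ frames. Let $V_\tau$ be the $d\times d$ matrix whose columns are the vectors $2(x_{i_l}-x_{i_0})$, followed by zero columns. Put
\[
\Phi_\tau(a)=x_{i_0}+V_\tau a,\qquad I_\tau=\{j:\ x_j\in\Phi_\tau([-1,1]^d)\}.
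\]
For $j\in I_\tau$, let $a_{\tau,j}\in[-1,1]^d$ be the preimage of $x_j$ whose last $d-d'$ coordinates vanish.

We use the following result of Awerbuch and Kleinberg \cite{AK}. Given a finite set $U\subset\RR^d$, one can find in $|U|\operatorname{poly}(d)$ operations a basis of its span, drawn from $U$, in which every element of $U$ has coordinates in $[-2,2]$.

The \emph{cells} of $g\in\calF_1$ are formed greedily. While some index is unassigned, let $i_0$ be the first such index and let
\[
A_0=\{j\text{ unassigned}:\ 4d(x_j-x_{i_0})\in M_g(x_{i_0})\}.
\]
Apply the result above to $\{x_j-x_{i_0}:j\in A_0\}$. This gives a frame $\tau$ with $A_0\subset I_\tau$. The next cell $A$ consists of all unassigned indices in $I_\tau$. Since $M_g(x_{i_0})$ is symmetric and convex, and since no two starting points $x_{i_0}$ lie in the same set of Theorem \ref{thm.structure}(b),
\begin{equation}\label{eq.cells}
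V_\tau[-2,2]^d\subset M_g(x_{i_0})\ \text{ for each cell},\qquad\text{and there are at most $K$ cells.}
\end{equation}
With $m=|I_\tau|$ and $m^*=\lfloor m/2+b\sqrt m\rfloor+1$, let $\Rlo_\tau$ be the $m^*$-th largest and $\Rup_\tau$ the $m^*$-th smallest of the residuals $g(x_j)-Y_j$, $j\in I_\tau$. If $m^*>m$, set $\Rlo_\tau=-\infty$ and $\Rup_\tau=+\infty$.

\paragraph{Step 1: descent.} Start from $u_j=B$ for all $j$, and repeat the following $\lceil16\log N\rceil$ times. Form the cells of $g=g_u$. For each cell $A$, with frame $\tau$, and each $j\in A$, update
\begin{equation}\label{eq.update}
u_j\leftarrow\max\Big\{-B,\ \Big\lceil g(x_j)-\tfrac14\big(\Rlo_\tau-3\eps\big)_+\Big\rceil_\eps\Big\}.
\end{equation}
The heights $u_j$ always remain in $[-B,B]\cap\eps\ZZ$.

\paragraph{Step 2: local selection.} We need a form of Bronshtein's net that can be listed explicitly.

\begin{lemma}\label{lem.net}
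Let $c_d=7^d(d+3)$. For each integer $k\ge1$ there is a family $\calN_k$ of at most $\exp(c_dk^d)$ functions $[-1,1]^d\to[-1,1]$ with the following property. Every convex $\phi:[-2,2]^d\to[-1,1]$ is within $(1+d/8)k^{-2}$ of some member, uniformly on $[-1,1]^d$. Each member can be listed, and evaluated at a point, in $(7k)^d\operatorname{poly}(d)$ operations.
\end{lemma}

Let $k$ be the largest integer with $c_dk^d\le\log N$. If $k\ge1$, put $\calN=\calN_k$ and $\omega=(1+d/8)k^{-2}$. Otherwise put $\calN=\{0\}$ and $\omega=1$. In both cases
\begin{equation}\label{eq.omega}
|\calN|\le N,\qquad\omega\le C_d(\log N)^{-2/d}.
\end{equation}

Let $g=g_u$ be the envelope at the end of Step 1, and form its cells. For a cell $A$ with frame $\tau$, let $\Rup_\tau^{\,\circ}$ be $\Rup_\tau$ clipped to $[0,2B]$. With $e_1,\dots,e_d$ the coordinate vectors, define $\theta_0$, $\theta=(\theta_1,\dots,\theta_d)$ and $r$ by
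\[
\theta_0=\lfloor g(\Phi_\tau(0))\rfloor_\eps,\qquad
\theta_l=\lfloor g(\Phi_\tau(e_l))-g(\Phi_\tau(0))\rfloor_\eps,\qquad
r=\big\lceil4\Rup_\tau^{\,\circ}+(2d+5)\eps\big\rceil_\eps .
\]
The \emph{candidates} on $A$ are the vectors
\begin{equation}\label{eq.candidates}
v=\big(\theta_0+\ip{\theta}{a_{\tau,j}}+r\,\nu(a_{\tau,j})\big)_{j\in A},\qquad\nu\in\calN .
\end{equation}
For two candidates $v,v'$, let $J=\{j\in A:|v_j-v_j'|>4r\omega\}$ and
\begin{equation}\label{eq.test}
D(v,v')^2=\sum_{j\in J}(v_j-v_j')^2,\qquad
S(v,v')=\sum_{j\in J}(v_j-v_j')\sign\Big(Y_j-\frac{v_j+v_j'}2\Big).
\end{equation}
Choose a candidate $\widehat v$ that minimizes
\[
\rho(v):=\max\{D(v,v'):\ v'\text{ a candidate with }S(v,v')\le0\},
\]
and set $\widetilde y_j=\widehat v_j$ for $j\in A$.

\paragraph{Step 3: unknown scale and unbounded covariates.} Return to the model \eqref{eq.model}, with $n\geq3$. Divide $\RR^d$ into the shells $\calS_0=[-1,1]^d$ and $\calS_s=\{2^{s-1}<\|x\|_\infty\le2^s\}$, $s\ge1$. For each $L\in\{1,2,4,\dots,2^{\lceil\log_2n\rceil}\}$ and each shell containing data, run Steps 1 and 2 with $N=n$ on the sample
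\[
\{(2^{-s}X_i,\ 2^{-s}Y_i/L):\ X_i\in\calS_s\},
\]
and multiply the output by $2^sL$. Together the shells give a vector $\widetilde y^{\,L}\in\RR^n$. Let $\widehat L$ be the smallest $L$ in the grid such that
\begin{equation}\label{eq.lepski}
l_2(\widetilde y^{\,L},\widetilde y^{\,L'})\le(L')^2\delta_n\qquad\text{for all }L'\ge L\text{ in the grid}.
\end{equation}
The threshold is quadratic in $L'$ so that it eventually dominates the unknown constants in our error bounds.

\paragraph{Step 4: convex fit.} For $p\in\{1,2\}$, let $(\widehat z_i,\widehat\xi_i)_{i\le n}$ solve
\begin{equation}\label{eq.program}
\begin{aligned}
\min_{z_i,\xi_i}\quad&\frac1n\sum_{i=1}^n\big|\widetilde y^{\,\widehat L}_i-z_i\big|^p+\delta_n^p\max_{i}\|\xi_i\|_\infty\\
\text{s.t.}\quad&z_j\ge z_i+\ip{\xi_i}{X_j-X_i},\qquad1\le i,j\le n .
\end{aligned}
\end{equation}
Our estimator is $\widehat f(x):=\max_i\{\widehat z_i+\ip{\widehat\xi_i}{x-X_i}\}$. For $p=1$, \eqref{eq.program} is the linear program of \cite{BGYZ} with denoised responses, radius $\delta_n$, and no cap on the slopes. For $p=2$ it is a convex quadratic program.

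\subsection{Rate of Convergence}\label{sect.rate}

Fix $q>2+8/d$ and $\mu\ge1$, and write $\widehat\mu_n=\frac1n\sum_i(1\vee\|X_i\|_\infty)^q$.

\begin{assumption}\label{ass.design}
The covariates are i.i.d.\ with law $P_X$, and $\EE(1\vee\|X\|_\infty)^q<\mu$.
\end{assumption}

\begin{assumption}\label{ass.noise}
There is $\kappa>0$ such that, conditionally on the covariates, the errors are independent and
\[
\max\{\PP(\calE_i\ge t),\ \PP(\calE_i\le-t)\}\le\tfrac12-\kappa t\qquad\text{for }0<t\le1 .
\]
\end{assumption}

\begin{remark}
Both assumptions follow from those of \cite{BGYZ}, for suitable $\mu$ and $\kappa$. For $d>4$, four finite moments suffice in Assumption \ref{ass.design}, and $P_X$ may be singular or discrete. Assumption \ref{ass.noise} holds if the errors have median zero and densities bounded below on a common neighborhood of zero. It allows Cauchy, asymmetric and heteroscedastic errors.
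\end{remark}

The first result concerns the normalized problem and is uniform over all designs.

\begin{theorem}\label{thm.fixed}
Consider \eqref{eq.normalized} with arbitrary deterministic points $x_j$, under Assumption \ref{ass.noise}. There is $C=C(d,\kappa)$ such that, with probability at least $1-N^{-3}$, the output of Steps 1 and 2 satisfies
\[
\sum_{j=1}^n\big(\widetilde y_j-f_*(x_j)\big)^2\le C\big(n^{d/(d+4)}+\log N\big).
\]
\end{theorem}

The main theorem follows. None of $q,\mu,\kappa,L_*$ is known to the estimator.

\begin{theorem}\label{thm.rate}
Let $d\ge1$ and $p\in\{1,2\}$. Suppose that Assumption \ref{ass.noise} holds and that $\max\{|f_*(0)|,\|\nabla f_*\|_\infty\}\le L_*$. There are constants $C$ and $n_0$, depending only on $d,q,\mu,\kappa,L_*$, such that the following hold for $n\ge n_0$.
\begin{enumerate}
\item[(a)] For every deterministic design with $\widehat\mu_n\le\mu$, with probability at least $1-1/n$,
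\[
l_p(\widehat f,f_*)\le Cn^{-2/(d+4)}\qquad\text{and}\qquad\|\nabla\widehat f\|_\infty\le C .
\]
\item[(b)] Under Assumption \ref{ass.design},
\[
\PP\Big(l_p(\widehat f,f_*)+\|\widehat f-f_*\|_{L^p(P_X)}>Cn^{-2/(d+4)}\Big)\le\frac2n+\PP(\widehat\mu_n>\mu),
\]
and the right side tends to zero.
\item[(c)] On any input, $\widehat f$ is computed by solving $O(n^2\log^2n)$ linear programs of the form \eqref{eq.envelope} and one program \eqref{eq.program}, with $n^3\log n\cdot\operatorname{poly}(d)$ further arithmetic operations. The implied constants here are absolute.
\end{enumerate}
For errors with conditional mean zero and variance at most $L_*^2$, the same conclusions hold, without Assumption \ref{ass.noise}, for the variant described in Appendix C.
\end{theorem}

\begin{remark}
The rate is optimal already for Gaussian errors and uniform covariates on a cube. For squared loss see \cite{BGS,HW}. The classical construction of Stone \cite{Stone} also covers absolute loss: one adds to $|x|^2$ smooth bumps of width $h=n^{-1/(d+4)}$ and height $\pm ch^2$, which preserves convexity when $c$ is small.
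\end{remark}

\begin{remark}
Suppose that the covariates are bounded and that a bound on $|f_*|$ over their support is known. Then $\mu$ can be chosen so that $\widehat\mu_n\le\mu$ always. Truncating the $p=2$ estimator at the known bound gives expected squared risk $O(n^{-4/(d+4)})$, because $1/n\le\delta_n^2$. This is the form in which the result of \cite{KP} is stated.
\end{remark}

\begin{remark}
The constant $C$ grows rapidly with $d$, and we have not optimized its dependence on $L_*$ or $\kappa$. We report no experiments and make no claim about performance at moderate sample sizes. Theorem \ref{thm.rate} does not assert a faster rate for \eqref{eq.drcr} applied to the raw responses.
\end{remark}

\appendix

\section*{Appendix A. Proofs of Theorems \ref{thm.fixed} and \ref{thm.rate}}

We begin with four lemmas on the normalized problem, whose proofs are in Appendix B. Until the end of the proof of Theorem \ref{thm.fixed}, constants $C$ depend only on $d$ and $\kappa$. Write
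\[
R=g-f_*,\qquad R_j=R(x_j),\qquad t_\tau=\frac{2b}{\kappa\sqrt{|I_\tau|}} .
\]
The first lemma holds for all $g$ at once, so the same data can be reused in every round.

\begin{lemma}\label{lem.order}
There is an event $\Omega_1$ of probability at least $1-\frac12N^{-3}$ on which, for every frame $\tau$ and every function $g$,
\[
\Rlo_\tau\le\max_{j\in I_\tau}R_j,\qquad\Rup_\tau\ge\min_{j\in I_\tau}R_j,
\]
and, if $t_\tau\le1$,
\[
\Rlo_\tau\ge\min_{j\in I_\tau}R_j-t_\tau,\qquad\Rup_\tau\le\max_{j\in I_\tau}R_j+t_\tau .
\]
\end{lemma}

\begin{lemma}\label{lem.descent}
On $\Omega_1$, every envelope in Step 1 satisfies $g\ge f_*$ on $\RR^d$, and the final envelope satisfies
\[
\sum_jR_j^2\le C(n\eps^2+K\log N).
\]
\end{lemma}

\begin{lemma}\label{lem.local}
On $\Omega_1$, every cell $A$ of Step 2 has a candidate $v^\circ$ with $\max_{j\in A}|v_j^\circ-f_*(x_j)|\le r\omega$. Moreover,
\[
\sum_{\text{cells}}|A|\,r^2\le C(n\eps^2+K\log N).
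\]
\end{lemma}

The cells and candidates in Step 2 depend on the errors. We handle this by a union bound over everything that Step 2 could produce. Put $B'=10d+14$. A \emph{record} is a tuple $(\tau,\theta_0,\theta,r,\nu,\nu')$ in which $\tau$ is a frame, $\nu,\nu'\in\calN$, the numbers $\theta_0,\dots,\theta_d,r$ lie in $\eps\ZZ\cap[-B',B']$, and $r>0$. The values computed in Step 2 always lie in this range, since $|\theta_0|\le B$, $|\theta_l|\le4d+1$ and $r\le8B+2d+6$.

A \emph{configuration} is a sequence of at most $K$ records. Its frames $\tau_1,\tau_2,\dots$ determine disjoint cells
\[
A_l=I_{\tau_l}\setminus\bigcup_{l'<l}I_{\tau_{l'}} .
\]
Each record determines, through \eqref{eq.candidates}, two vectors $v,v'$ on its cell, and hence the quantities \eqref{eq.test}. Call the configuration \emph{valid} if, for each record, $|v_j-f_*(x_j)|\le r\omega$ throughout its cell. The set of valid configurations is deterministic.

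\begin{lemma}\label{lem.tests}
There is an event $\Omega_2$ of probability at least $1-\frac12N^{-3}$ on which every valid configuration satisfies
\[
\sum_{\text{records}}S(v,v')\le0\quad\Longrightarrow\quad\sum_{\text{records}}D(v,v')^2\le CK\log N .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm.fixed}]
Work on $\Omega_1\cap\Omega_2$. On each cell take $v^\circ$ from Lemma \ref{lem.local}, and take $v'$ attaining the maximum in $\rho(v^\circ)$. These pairs form a valid configuration in which every $S(v^\circ,v')\le0$. Lemma \ref{lem.tests} gives
\[
\sum_{\text{cells}}\rho(v^\circ)^2\le CK\log N .
\]
Since $S$ is antisymmetric, either $S(v^\circ,\widehat v)\le0$ or $S(\widehat v,v^\circ)\le0$. Since $D$ is symmetric,
\[
D(\widehat v,v^\circ)\le\max\{\rho(v^\circ),\rho(\widehat v)\}=\rho(v^\circ).
\]
Coordinates outside $J$ differ by at most $4r\omega$. Hence
\[
\sum_{j\in A}\big(\widehat v_j-f_*(x_j)\big)^2\le2\big(\rho(v^\circ)^2+16|A|r^2\omega^2\big)+2|A|r^2\omega^2 .
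\]
Sum over the cells and use Lemma \ref{lem.local} and $\omega\le C_d$. The total error is at most
\[
C\big(n\omega^2\eps^2+K\log N\big).
\]
By \eqref{eq.omega} and the choice of $\eps$, we have $\omega\eps\le Cn^{-2/(d+4)}$ and $K\le C(1+n^{d/(d+4)}/\log N)$. The theorem follows.
\end{proof}

From here on, constants may depend on $d,q,\mu,\kappa,L_*$. Put $\beta=d/(d+4)$, so that $q\beta>2$ and $\delta_n^2=n^{\beta-1}$. One more lemma passes from the sample to the population.

\begin{lemma}\label{lem.population}
Let Assumption \ref{ass.design} hold, and fix $\Lambda\ge L_*$ and $p\in\{1,2\}$. With probability at least $1-1/n$, either $\widehat\mu_n>\mu$, or every $f\in\calF_\Lambda$ with $|f(0)|\le\Lambda$ satisfies
\[
\|f-f_*\|_{L^p(P_X)}^p\le C\big(l_p(f,f_*)^p+\delta_n^p\big).
\]
Here $C$ depends only on $d,q,\mu,\Lambda$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm.rate}]
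(a) Let $L\ge L_*$ be in the grid. The rescaled problem on $\calS_s$ has regression function $x\mapsto f_*(2^sx)/(2^sL)$, so it is of the form \eqref{eq.normalized}. Dividing the errors by $2^sL\ge1$ preserves Assumption \ref{ass.noise} with the same $\kappa$. There are at most $n^2$ pairs consisting of a grid value and an occupied shell. With probability at least $1-1/n$, Theorem \ref{thm.fixed} therefore applies to all such pairs with $L\ge L_*$.

Let $n_s$ be the number of points in $\calS_s$. Since $\widehat\mu_n\le\mu$, we have $n_s\le2^q\mu n2^{-qs}$. In particular, occupied shells have $2^s\le Cn^{1/q}$. Thus
\[
n\,l_2(\widetilde y^{\,L},f_*)^2\le CL^2\sum_{s:\,n_s\ge1}4^s(n_s^\beta+\log n)
\le CL^2\Big(n^\beta\sum_{s\ge0}2^{(2-q\beta)s}+n^{2/q}\log n\Big)\le CL^2n^\beta .
\]
So there is a constant $C_1$ such that $l_2(\widetilde y^{\,L},f_*)\le C_1L\delta_n$ for all grid values $L\ge L_*$.

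Let $L_0$ be the least power of two that is at least $\max\{1,L_*,2C_1\}$, and take $n_0=\max\{3,L_0\}$. Then $L_0$ is in the grid. For $L'\ge L_0$,
\[
l_2(\widetilde y^{\,L_0},\widetilde y^{\,L'})\le2C_1L'\delta_n\le(L')^2\delta_n .
\]
Hence $\widehat L\le L_0$. Applying \eqref{eq.lepski} with $L=\widehat L$ and $L'=L_0$ gives
\[
l_p(\widetilde y^{\,\widehat L},f_*)\le l_2(\widetilde y^{\,\widehat L},f_*)\le2L_0^2\delta_n .
\]

The values and subgradients of $f_*$ are feasible in \eqref{eq.program}. Also $\widehat f(X_i)=\widehat z_i$ and $\|\nabla\widehat f\|_\infty\le\max_i\|\widehat\xi_i\|_\infty$. Therefore
\[
l_p(\widehat f,\widetilde y^{\,\widehat L})^p+\delta_n^p\|\nabla\widehat f\|_\infty\le\big((2L_0^2)^p+L_*\big)\delta_n^p .
\]
This bounds $\|\nabla\widehat f\|_\infty$, and the triangle inequality completes the proof of (a).

(b) Apply (a) conditionally on the covariates, on the event $\widehat\mu_n\le\mu$. When its conclusion holds,
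\[
|\widehat f(0)|\le L_*+l_1(\widehat f,f_*)+\big(\|\nabla\widehat f\|_\infty+L_*\big)\frac1n\sum_i\|X_i\|_1\le C .
\]
Lemma \ref{lem.population}, with a constant $\Lambda$, then gives the population bound. The law of large numbers gives $\PP(\widehat\mu_n>\mu)\to0$.

(c) Forming the cells on a shell takes $O(n_s^2)$ evaluations of the envelope and $n_s^2\operatorname{poly}(d)$ other operations. There are $O(\log n)$ rounds and $O(\log n)$ values of $L$, and $\sum_sn_s^2\le n^2$. Step 2 needs $d+1$ further evaluations for each cell. Each of these except $g(\Phi_\tau(0))$ corresponds either to a zero column, and needs no new program, or to one of the fewer than $n_s$ nonzero columns of $V_\tau$. So Step 2 also uses $O(n_s^2)$ programs.

A cell has at most $n$ candidates. Each coordinate of a candidate costs $\log n\cdot\operatorname{poly}(d)$ operations, because $(7k)^d\le\log n$. All pairwise tests on a cell $A$ cost $O(n^2|A|)$ operations, which sums to $O(n^3)$ for each $L$. This proves the stated counts.

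The rounding in \eqref{eq.update} prevents bit lengths from growing between rounds. Replacing $b$ and $\delta_n$ by rational upper bounds within a factor of two changes only the constants. The running time is therefore also polynomial in the bit length of the data.
\end{proof}

\section*{Appendix B. Proofs of Lemmas}

\begin{proof}[Proof of Lemma \ref{lem.net}]
As in \cite{Bronshtein}, we reduce to functions with bounded second differences, which we count as in \cite{KT}. Define the Moreau envelope
\[
F(z)=\inf_{y\in[-2,2]^d}\big\{\phi(y)+|z-y|^2/2\big\}.
\]
It is convex, $F(z)-|z|^2/2$ is concave, and $-1\le F\le1+d/2$ on $[-3,3]^d$.

Let $a\in[-1,1]^d$ and $\xi\in\partial\phi(a)$. Then $\|\xi\|_\infty\le2$, so $a+\xi\in[-3,3]^d$. Taking $y=a$ bounds $F$ from above, and replacing $\phi$ by its supporting plane at $a$ bounds $F$ from below. For every $z$ this gives
\[
\phi(a)-\tfrac12|z-a-\xi|^2\le F(z)-\tfrac12|z-a|^2\le\phi(a).
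\]
Let $\Gamma=k^{-1}\ZZ^d\cap[-3,3]^d$ and $\alpha(z)=\lfloor k^2F(z)\rfloor$. Some point of $\Gamma$ is within $\sqrt d/(2k)$ of $a+\xi$. Hence
\[
\nu_\alpha(a):=\max_{z\in\Gamma}\big\{k^{-2}\alpha(z)-\tfrac12|z-a|^2\big\}
\]
is within $(1+d/8)k^{-2}$ of $\phi(a)$. Clipping it to $[-1,1]$ does not increase the error.

Along each grid line in the direction $e_1$, the second differences of $k^2F$ lie in $[0,1]$. Those of $\alpha$ therefore lie in $\{-1,0,1,2\}$. Let $\calN_k$ consist of the clipped functions $\nu_\alpha$ for all integer arrays $\alpha$ that have such second differences and whose first two entries on each line lie in $[-k^2,(1+d/2)k^2]$. There are at most $(7k)^{d-1}$ lines, and each has at most
\[
\big((d+3)k^2\big)^2\,4^{6k}\le e^{7(d+3)k}
\]
possible fillings. This gives the bound on $|\calN_k|$. The arrays are listed by running through these independent choices, and $|\Gamma|\le(7k)^d$.
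\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.order}]
Fix $\tau$ and let $m=|I_\tau|$. Assumption \ref{ass.noise} gives $\PP(\calE_j>0)\le\frac12$ and $\PP(\calE_j<0)\le\frac12$. If $t_\tau\le1$, it also shows that $\PP(\calE_j\le t_\tau)$ and $\PP(\calE_j\ge-t_\tau)$ are at least $\frac12+2b/\sqrt m$. By Hoeffding's inequality, the following statements about the errors indexed by $I_\tau$ hold outside an event of probability $4e^{-2b^2}$:
\begin{itemize}
\item fewer than $m^*$ are positive, and fewer than $m^*$ are negative;
\item if $t_\tau\le1$, at least $m^*$ are at most $t_\tau$, and at least $m^*$ are at least $-t_\tau$.
\end{itemize}
These statements do not involve $g$. Since $g(x_j)-Y_j=R_j-\calE_j$, they imply the four inequalities for every $g$. A union bound over frames costs at most $4n^{d+1}e^{-2b^2}\le4N^{-6}\le\frac12N^{-3}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.descent}]
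Suppose that $u_j\ge f_*(x_j)$ for all $j$, as is true initially. Then $g=g_u\ge f_*$ on $\RR^d$, and $0\le R_j\le2B$. Theorem \ref{thm.structure}(a) and \eqref{eq.cells} show that the frame of each cell satisfies
\begin{equation}\label{eq.harnack}
\sup_{a\in[-2,2]^d}R(\Phi_\tau(a))\le4\min_{j\in I_\tau}R_j+3\eps .
\end{equation}
Let $j$ belong to this cell. Lemma \ref{lem.order} and \eqref{eq.harnack} give $\Rlo_\tau\le4R_j+3\eps$. So the amount subtracted in \eqref{eq.update} is at most $R_j$. The new height is therefore at least $f_*(x_j)$, and the truncation at $-B$ has no effect. This proves the first assertion by induction.

Let $R_j'$ be the gap at $x_j$ after the update. If $t_\tau\le1$, the same two facts give $\Rlo_\tau\ge\frac14(R_j-3\eps)-t_\tau$. Hence
\[
R_j'\le R_j-\tfrac14(\Rlo_\tau-3\eps)+\eps\le\tfrac{15}{16}R_j+2\eps+\tfrac14t_\tau .
\]
If $t_\tau>1$, we use $R_j'\le R_j+\eps$ and $R_j\le2B$. In both cases
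\[
0\le R_j'\le\tfrac{15}{16}R_j+2\eps+Bt_\tau .
\]
Each cell $A$ is contained in its $I_\tau$, so
\begin{equation}\label{eq.variance}
\sum_{\text{cells}}|A|\,t_\tau^2\le4b^2K/\kappa^2 .
\end{equation}
For the Euclidean norms of the vectors of gaps, it follows that
\[
|R'|\le\tfrac{15}{16}|R|+2\eps\sqrt n+2Bb\sqrt K/\kappa .
\]
The initial norm is at most $2B\sqrt n$, and $(15/16)^{16\log N}\le1/N\le\eps$. Iterating proves the second assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.local}]
Fix a cell. Put $\gamma=g\circ\Phi_\tau$, and let $\zeta=V_\tau^\top\xi$ for some $\xi\in\partial g(x_{i_0})$. By \eqref{eq.flat} and \eqref{eq.cells},
\[
0\le\gamma(a)-\gamma(0)-\ip{\zeta}{a}\le\eps\qquad\text{on }[-2,2]^d .
\]
Thus $|\theta_l-\zeta_l|\le\eps$ for each $l\geq1$, and
\[
|\gamma(a)-\theta_0-\ip{\theta}{a}|\le(2d+2)\eps\qquad\text{on }[-2,2]^d .
\]
Lemma \ref{lem.order} and the bound $R_j\le2B$ give $\Rup_\tau^{\,\circ}\ge\min_{j\in I_\tau}R_j$. By \eqref{eq.harnack}, $0\le R\circ\Phi_\tau\le4\Rup_\tau^{\,\circ}+3\eps$ on $[-2,2]^d$. Therefore the convex function
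\[
\phi(a)=\frac{f_*(\Phi_\tau(a))-\theta_0-\ip{\theta}{a}}{r}
\]
maps $[-2,2]^d$ into $[-1,1]$. A member of $\calN$ within $\omega$ of $\phi$ gives the candidate $v^\circ$.

Next, $\Rup_\tau^{\,\circ}\le\max_{j\in I_\tau}R_j+2Bt_\tau$. This follows from Lemma \ref{lem.order} if $t_\tau\le1$, and from the clipping otherwise. Using \eqref{eq.harnack} again, we get
\[
r\le16R_j+(2d+18)\eps+8Bt_\tau\qquad\text{for every }j\in A .
\]
Square this, sum over $j$, and apply Lemma \ref{lem.descent} and \eqref{eq.variance}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.tests}]
There are at most $n^{d+1}(2B'N+1)^{d+2}N^2\le N^{C_d}$ records. Hence there are at most $N^{C_dK}$ configurations.

Fix a valid configuration. For an index $j$ in the set $J$ of one of its records, put $\Delta_j=v_j-v_j'$ and $\bar v_j=(v_j+v_j')/2$. Then $4r\omega<|\Delta_j|\le2r\le2B'$. Validity gives
\begin{equation}\label{eq.margin}
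\tfrac14|\Delta_j|\le\sign(\Delta_j)\big(f_*(x_j)-\bar v_j\big)\le\tfrac34|\Delta_j| .
\end{equation}
By Assumption \ref{ass.noise},
\[
\EE\big[\Delta_j\sign(Y_j-\bar v_j)\big]\ge2\kappa|\Delta_j|\min\{|\Delta_j|/4,\,1\}\ge\kappa\Delta_j^2/B' .
\]
The cells are disjoint, so these variables are independent. Each is bounded in absolute value by $|\Delta_j|$. Hoeffding's inequality yields
\begin{equation}\label{eq.tail}
\PP\Big(\sum_{\text{records}}S(v,v')\le0\Big)\le\exp\Big(-c\sum_{\text{records}}D(v,v')^2\Big)
\end{equation}
with $c=\kappa^2/(2B'^2)$. Take a union bound over the valid configurations with $\sum D(v,v')^2>CK\log N$, choosing $C$ large enough.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.population}]
Put $\pi_s=2^{-qs}$. We have $P_X(\calS_s)\le2^q\mu\pi_s$, and $n_s/n\le2^q\mu\pi_s$ whenever $\widehat\mu_n\le\mu$. Put $H_s=(2d+1)\Lambda2^s$. For $f$ as in the lemma, the function $a\mapsto f(2^sa)/H_s$ is convex and maps $[-2,2]^d$ into $[-1,1]$. The same holds for $f_*$.

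Consider a shell with $n\pi_s\ge1$, and let $k_s=\lceil(n\pi_s)^{1/(d+4)}\rceil$. For $\nu\in\calN_{k_s}$, define
\[
W(x)=2^{-p}\big|\nu(2^{-s}x)-f_*(x)/H_s\big|^p\,\mathbf 1\{x\in\calS_s\}\in[0,1].
\]
Since $\EE e^{-W(X)}\le e^{-\EE W(X)/2}$, Markov's inequality gives
\[
\PP\Big(\tfrac12\EE W(X)>\frac1n\sum_iW(X_i)+t\Big)\le e^{-nt}.
\]
Take $t=(c_dk_s^d+2\log n)/n$ and a union bound over $\nu$ and over the at most $n$ shells with $n\pi_s\geq1$. The total failure probability is at most $1/n$. Outside this event, and when $\widehat\mu_n\le\mu$, approximating $f$ by Lemma \ref{lem.net} gives
\[
\int_{\calS_s}|f-f_*|^p\,dP_X\le\frac Cn\sum_{X_i\in\calS_s}|f(X_i)-f_*(X_i)|^p
+C2^{sp}\Big(\pi_sk_s^{-2p}+\frac{k_s^d+\log n}{n}\Big).
\]
The three remainder terms sum as follows, over the shells with $n\pi_s\ge1$:
\begin{align*}
\sum_s2^{sp}\pi_sk_s^{-2p}&\le\delta_n^p\sum_s2^{sp}\pi_s^{1-2p/(d+4)}\le C\delta_n^p,\\
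\sum_s2^{sp}k_s^d/n&\le C\delta_n^2\sum_s4^s\pi_s^\beta\le C\delta_n^2,\\
\sum_s2^{sp}(\log n)/n&\le Cn^{2/q-1}\log n\le C\delta_n^2 .
\end{align*}
Each line uses $q\beta>2$. On the remaining shells we use $|f-f_*|\le2H_s$. They contribute at most
\[
C\sum_{s:\,n\pi_s<1}4^s\pi_s\le Cn^{2/q-1}\le C\delta_n^2 .
\]
Since $\delta_n^2\le\delta_n^p$, the lemma follows.
\end{proof}

\section*{Appendix C. Errors with Mean Zero}

Suppose that, conditionally on the covariates, the errors are independent with mean zero and variance at most $L_*^2$. In each normalized problem with $L\ge L_*$, the variance is then at most one. Assumption \ref{ass.noise} was used only in Lemma \ref{lem.order} and in \eqref{eq.tail}. We modify the two statistics involved, using truncation as in Catoni \cite{Catoni}. The function $\psi(x)=\max\{-1,\min\{1,x\}\}$ is odd and satisfies
\[
e^{\pm\psi(x)}\le1\pm x+x^2\qquad\text{for all real }x .
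\]

\paragraph{Confidence bounds.} For a frame with $m=|I_\tau|$, put $\lambda=b/\sqrt m$ and
\[
\bar Y_\tau=\frac1{m\lambda}\sum_{j\in I_\tau}\psi(\lambda Y_j),\qquad s_\tau=(B^2+3)\lambda .
\]
Since $\EE Y_j^2\le B^2+1$,
\[
\EE\exp\Big(\pm\sum_{j\in I_\tau}\psi(\lambda Y_j)\Big)\le\exp\Big(\pm\lambda\sum_{j\in I_\tau}f_*(x_j)+m\lambda^2(B^2+1)\Big).
\]
By Markov's inequality, $\bar Y_\tau$ is within $s_\tau$ of the average of $f_*$ over $I_\tau$, except with probability $2e^{-2b^2}$. Redefine
\[
\Rlo_\tau=\frac1m\sum_{j\in I_\tau}g(x_j)-\bar Y_\tau-s_\tau,\qquad\Rup_\tau=\Rlo_\tau+2s_\tau .
\]
A union bound over frames proves Lemma \ref{lem.order} with $t_\tau=2s_\tau$, which corresponds to $\kappa=1/(B^2+3)$.

\paragraph{Tests.} Put $\lambda'=1/(8(4B'^2+1))$. In the notation of \eqref{eq.margin}, redefine
\[
S(v,v')=\sum_{j\in J}\psi\big(\lambda'\Delta_j(Y_j-\bar v_j)\big).
\]
This statistic is antisymmetric. In a valid configuration, \eqref{eq.margin} gives $\EE[\Delta_j(Y_j-\bar v_j)]\ge\Delta_j^2/4$ and $\EE(Y_j-\bar v_j)^2\le4B'^2+1$. Hence
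\[
\EE\exp\big(-\psi(\lambda'\Delta_j(Y_j-\bar v_j))\big)\le1-\tfrac14\lambda'\Delta_j^2+\lambda'^2\Delta_j^2(4B'^2+1)\le\exp(-\lambda'\Delta_j^2/8).
\]
Independence and Markov's inequality give \eqref{eq.tail} with $c=\lambda'/8$.

The rest of Appendices A and B applies unchanged. This proves the last assertion of Theorem \ref{thm.rate}. \qed

\end{document}
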